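\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\newcommand{\B}{\mathcal B}
\newcommand{\pl}{\poly(\lambda)}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Decremental Connectivity in $O(m+n\poly\log\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Monte Carlo algorithm that maintains connectivity in an arbitrary undirected graph under edge deletions in $O(m+n\poly\log\log n)$ expected total time. A query takes $O(\log\log n/\log\log\log n)$ time. For any fixed $\eps>0$, we also obtain constant query time with $O(m+n\log^{\eps}n)$ expected total update time.

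The best previous bounds were $O(m+n\log^7 n)$, due to Aamand, Karczmarz, {\L}\k{a}cki, Parotsidis, Rasmussen, and Thorup [ICALP'23], and $O(m\log n(\log\log n)^2)$, which comes from fully dynamic connectivity. Our amortized cost per deletion is sublogarithmic at every density. This confirms a conjecture of {\L}\k{a}cki and Sankowski, and stands in contrast to the $\Omega(\log n)$ lower bound for the fully dynamic problem.
\end{abstract}

\section{Introduction}

We study an undirected graph with $n$ vertices and $m$ edges whose edges are deleted one at a time, while queries ask whether two given vertices are still connected. We show that all deletions can be processed in $O(m+n\poly\log\log n)$ expected time. This is optimal once the average degree exceeds a fixed power of $\log\log n$, and it is within a $\poly\log\log n$ factor of optimal for every graph.

Our algorithm is Monte Carlo and answers all queries correctly with high probability.\footnote{That is, with probability $1-O(n^{-\gamma})$ for any constant $\gamma$ chosen in advance. We abbreviate this as whp.} The deletions may depend on the answers to earlier queries.

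The closest earlier work is by Aamand, Karczmarz, {\L}\k{a}cki, Parotsidis, Rasmussen, and Thorup~\cite{AKL}. They improved an $O(m\log(n^2/m)+n\poly\log n)$ bound of Thorup~\cite{Tho99} to $O(m+n\log^7n)$, which settles the problem for $m\ge n\log^7 n$. For general graphs with $O(n)$ edges, nothing better than running a fully dynamic algorithm was known.

\subsection{Connectivity}

Fully dynamic connectivity has amortized update time $O(\log^2n/\log\log n)$ deterministically~\cite{HLT,Wul13}, and $O(\log n(\log\log n)^2)$ in expectation~\cite{HHKPT}. Recent work has concentrated on polylogarithmic worst-case bounds; see~\cite{MPY}.

\paragraph{Connectivity lower bounds.}
P\v{a}tra\c{s}cu and Demaine~\cite{PD} proved that the fully dynamic problem needs $\Omega(\log n)$ amortized time per operation. With deletions alone, polylogarithmic worst-case update time forces $\Omega(\log n/\log\log n)$ query time~\cite{AHR}, but this does not restrict amortized bounds. {\L}\k{a}cki and Sankowski~\cite{LS} conjectured that in general graphs $m$ deletions can be processed in $o(m\log n)$ time. The results of~\cite{Tho99,AKL} give this when the graph is dense enough. Ours gives it for all $m=\Omega(n)$.

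\paragraph{Other cases of optimal decremental connectivity.}
Linear total time is known for forests~\cite{ASS}, planar graphs~\cite{LS}, and minor-free graphs~\cite{HR}. These algorithms cut the input into small regions with few boundary vertices. A bounded-degree expander has no such decomposition.

\subsection{Results}

The statement we improve is the following. Its authors derive it from a reduction that applies to $c$-edge-connectivity in general.

\begin{theorem}[Aamand et al.~\cite{AKL}]\label{t:old}
There is a Monte Carlo decremental connectivity algorithm with $O(1)$ query time that, whp, is correct and has total update time $O(m+n\log^7n)$.
\end{theorem}

Our main result is a trade-off.

\begin{theorem}\label{t:main}
There is a constant $C$ such that for every integer $f$ with $(\log\log n)^C\le f\le\log^{1/4}n$ there is a Monte Carlo decremental connectivity algorithm on the word RAM with expected total update time $O(m+nf^6)$ and worst-case query time $O(\log\log n/\log f)$. The algorithm is correct whp.
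\end{theorem}

Choosing $f$ as small as possible, or close to $\log^{\eps/6}n$, gives the two bounds in the abstract.

\begin{corollary}
Decremental connectivity can be solved with
\begin{enumerate}[label=(\alph*),nosep]
\item $O(m+n\poly\log\log n)$ expected total update time and $O(\log\log n/\log\log\log n)$ query time;
\item $O(m+n\log^\eps n)$ expected total update time and $O(1)$ query time, for any fixed $\eps>0$.
\end{enumerate}
\end{corollary}

We do not reach the ideal bound of $O(m+n)$, and we have not optimized the exponent of $\log\log n$. Our improvement concerns connectivity only. We do not improve the bounds of~\cite{AKL} for $c\ge2$, and we do not try to save random bits.

\subsection{Techniques}

Two costs must be avoided. An operation on a global spanning forest takes logarithmic time, and so does, per edge, the usual scan of the smaller side of every split.

\subsubsection{A shallow certificate}
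We sample $n/\poly\log n$ \emph{terminals} and attach the other vertices to nearby terminals. Contracting each vertex into its terminal would leave a graph with few vertices, which is the setting of~\cite{AKL}. But deletions keep moving vertices between terminals, so the contracted graph is not decremental.

We therefore record the attachments in a circuit of OR gates of depth $\poly\log\log n$. The layers up to $i$ define a partition of the terminals. This partition is only ever refined, and a gate in these layers can move only between terminals of the same class. Each layer thus becomes a decremental problem on few vertices, however often its gates move.

The first layers perform a breadth-first search of bounded depth, as in~\cite{ES}. A vertex that is not reached has a small neighborhood. We cut out a cluster around it by ball growing~\cite{Awe}, handle the cluster with a small data structure, and search again with its components contracted. Each repetition halves the number of edges between clusters. Repeated contraction of balls goes back to~\cite{AKPW} and was used dynamically in~\cite{FG,CZ}. Our addition is a way to insert new clusters into the circuit without changing any of its partitions.

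\subsubsection{Maintaining small boundaries}
Within a layer we use a variant of the small cut certificate of~\cite{AKL}. A sparse sample of the edges does most of the work, and the remaining task is to list cuts of polylogarithmic size. We list them with the XOR trick~\cite{AGM,KKM}, using labels of only $O(\log\log n)$ bits. Many labels fit in a word, so scanning the smaller side becomes faster by a factor of nearly $\log n$. Word-level parallelism was used in a different way for worst-case connectivity in~\cite{KKPT}.

\subsubsection{Constant time per edge}
These ideas give $\poly\log\log n$ time per edge. To get constant time, we run the first search in a sample of the graph. Most edges then never enter the higher layers. They appear in a single layer, where vertices change terminals so rarely that the scans can be cached.

\section{Preliminaries}

\paragraph{Model.}
Graphs may have parallel edges but no loops, and $m\le n^{O(1)}$. We use a word RAM with $\Theta(\log n)$-bit words that can draw random integers. Logarithms are binary, $n$ is large, and $\lambda=\log\log n$. The exponent in $\pl$ is always an absolute constant, independent of $f$ and $C$.

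The correct answer to a query is determined by the graph. Until the first error, the deletions are therefore independent of our random choices. We fix the deletion sequence and extend it to an order on all edges. We cap the running time by a polynomial, so the failure of an event that holds whp can be ignored when we bound expected time.

\paragraph{Degrees.}
For $m\ge n\log^7n$ we use Theorem~\ref{t:old}. Otherwise we replace each vertex by a path of copies, each taking at most $\lceil 2m/n\rceil$ of its edges. The path edges are never deleted. This at most doubles $n$ and bounds the degrees by $\Delta=\lceil 2m/n\rceil+2=O(\log^7n)$. From now on $G=(V,E)$ is the current version of this graph, and $m$ stands for $n\Delta$, which is linear in the original input size.

\paragraph{Parameters and samples.}
We set
\begin{gather*}
q=1/\lceil\log^5n\rceil,\quad \delta=\lceil\log^7n\rceil,\quad W=\delta^2\lceil\log^2n\rceil,\quad k=\lceil\log^{20}n\rceil,\quad K=k\lceil\log^2n\rceil,\\
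g=2\lceil\log K\rceil+2,\quad D_1=2g(f\lceil\log K\rceil+1),\quad D=2\lceil\log(K\Delta)\rceil+1,\quad J=\lceil11\lambda\rceil+1.
\end{gather*}
Thus $g,D,J=O(\lambda)$ and $D_1=O(f\lambda^2)$. Each edge is \emph{sampled} independently with probability $f^{-5}$, and $S$ is the graph of sampled edges still present. Each of the sets $R_1,\dots,R_J$ contains each vertex independently with probability $1/k$. Their disjoint union $R$ is the set of \emph{terminals}, and $\mathbb E|R|=Jn/k$. The terminals of $R_1$ also get a uniformly random priority order.

\paragraph{Splits.}
When a class of a partition splits in two, the smaller side gets a new name and the larger side keeps the old one. In a universe of size $N$, an element is on the smaller side at most $\log N$ times. We use two standard tools.

\begin{lemma}[Holm, de Lichtenberg, and Thorup~\cite{HLT}]\label{l:hlt}
The components of a graph on $N$ vertices can be maintained in $O(\log^2N)$ amortized time per initial edge, insertion, or deletion. Given a set of distinguished vertices, at each split we can find the side that has fewer of them and list these in $O(\log N)$ time each.
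\end{lemma}

The second sentence is the usual augmentation of Euler tour trees by subtree counts.

A \emph{packed list} stores records of $\pl$ bits consecutively in machine words. The next lemma is folklore (compare~\cite{AH}) and is proved in Section~\ref{s:omitted}.

\begin{lemma}\label{l:pack}
After $o(n)$ preprocessing, each of the following takes $\pl(1+T/\log n)$ time on a packed list of $T$ records: appending it to another list; numbering its records in a field; sorting by a field; and listing the values that occur an odd number of times in a field. In additional time $\pl|\Lambda|$ we can extract the records whose value in a field lies in a given set $\Lambda$, or those whose value does not.
\end{lemma}

\section{Some Useful Properties of the Samples}

\begin{lemma}\label{l:hit}
Fix $n^{O(1)}$ vertex sets independently of $R_j$. Whp, each of them that avoids $R_j$ has at most $K$ vertices. In particular, whp, at all times every ball of $S$ that avoids $R_1$ has at most $K$ vertices.
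\end{lemma}
\begin{proof}
A larger set avoids $R_j$ with probability at most $(1-1/k)^K\le e^{-\log^2n}$.
\end{proof}

For an edge $e=uv$, let $S_e$ be the graph of sampled edges that are deleted after $e$. Call $e$ \emph{long} if $\dist_{S_e}(u,v)>g$ and at least one of $u,v$ has at most $K$ vertices within distance $g$ in $S_e$. The following proof combines the sampling argument of~\cite{KKT} with the girth argument for greedy spanners~\cite{ADDJS}.

\begin{lemma}\label{l:long}
The expected number of long edges is at most $3nf^5$.
\end{lemma}
\begin{proof}
Whether $e$ is long is independent of whether $e$ is sampled. It therefore suffices to show that the graph $H$ of sampled long edges has at most $3n$ edges. Every cycle of $H$ has more than $g+1$ edges, because its first deleted edge is long. If $H$ had more than $3n$ edges, it would have a subgraph $H'$ of minimum degree at least $4$. Let $e$ be the first deleted edge of $H'$. Then $H'-e\subseteq S_e$ has minimum degree at least $3$ and no cycle of length at most $g+1$. So both ends of $e$ have at least $2^{g/2}>K$ vertices within distance $g/2$, and $e$ is not long.
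\end{proof}

Let $N_1=\{v:\dist_S(v,R_1)\le D_1\}$. For $v\in N_1$, let $t(v)$ be the terminal of $R_1$ nearest to $v$ in $S$, with ties broken by priority. The \emph{key} of $v$ is the pair consisting of $\dist_S(v,R_1)$ and the priority of $t(v)$. The \emph{cell} of a terminal $t$ is $\{v\in N_1:t(v)=t\}$.

\begin{lemma}\label{l:cell}
Given $S$ and $R_1$, the key of a vertex changes at most $\mu=O(D_1^2\lambda)=f^2\pl$ times in expectation, and $O(\log^2n)$ times whp. Whp, every cell always has $2^{O(\lambda^2)}$ vertices.
\end{lemma}
\begin{proof}
The first part is the record argument of~\cite{Coh}. While $\dist_S(v,R_1)$ equals a fixed $d\le D_1$, the set of nearest terminals only shrinks. It has at most $\min\{n,\Delta^{D_1}\}$ elements, which leave in an order independent of the priorities. The $i$th last to leave is ever $t(v)$ only if it has the best priority among the last $i$. These events are independent and have probability $1/i$. So $t(v)$ takes $O(D_1\lambda)$ values in expectation, and $O(\log n)$ values whp by a Chernoff bound. Now sum over $d$.

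A cell is spanned by a tree of $S$ in which each $v$ has depth $\dist_S(v,R_1)$. For $v$ at depth $i\ge1$, the ball of radius $i-1$ around $v$ avoids $R_1$. By Lemma~\ref{l:hit}, the ball of radius $i$ has at most $K(\Delta+1)$ vertices. Doubling the depth thus multiplies the size of the tree by at most $K(\Delta+1)$. Hence a cell has at most $(K(\Delta+1))^{1+\lceil\log D_1\rceil}$ vertices.
\end{proof}

\section{The New Certificate}\label{s:cert}

\subsection{Circuits}

A \emph{circuit} has \emph{gates} in layers $0,\dots,L$ and \emph{wires} directed from lower to higher layers. Layer $0$ is $R$. Every other gate has at most two incoming wires, whose tails are its \emph{inputs}. A gate is \emph{alive} if it is a terminal or has an alive input, and \emph{dead} otherwise.

Every alive non-terminal gate chooses an alive input as its \emph{parent}. Following parents leads to a terminal, the \emph{root} of the gate. A gate with two alive inputs is a \emph{link}, and these inputs are its \emph{ends}.

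Let $\Gamma_i$ be the undirected graph formed by the alive gates of layers at most $i$ and the wires between them. Let $\Pi_i$ be the partition of $R$ given by the components of $\Gamma_i$. Then $\Pi_0$ consists of singletons. We obtain $\Pi_i$ from $\Pi_{i-1}$ by merging, for each link of layer $i$, the classes of the roots of its two ends.

Inserting a wire from an alive gate $a$ to a gate $b$ of layer $i$ is \emph{safe} in two cases: $b$ is a new gate without wires, or $b$ has exactly one input and that input is connected to $a$ in $\Gamma_{i-1}$. A \emph{round} is a sequence of safe insertions followed by wire deletions and changes of parents.

\begin{lemma}\label{l:mono}
In a round, no dead gate becomes alive and each $\Pi_i$ is only refined. The root of a surviving gate of layer at most $i$ stays within its class of the old $\Pi_i$. When a link of layer $i$ is inserted, the roots of its ends lie in one class of the old $\Pi_{i-1}$.
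\end{lemma}
\begin{proof}
A safe insertion adds to $\Gamma_i$ a pendant gate, an edge inside a component, or nothing. So it changes no partition and revives no gate. The last claim is the definition of safety. Deletions only remove gates and wires from $\Gamma_i$. A gate is therefore connected to both its old and its new root in the graph $\Gamma_i$ as it stood after the insertions.
\end{proof}

\paragraph{Steps and relays.}
Our circuit is a sequence of \emph{steps}, each occupying $O(\lambda)$ layers. The last layer of step $s$ has a gate $x_v^s$ for every vertex $v$, with a permanent wire from $x_v^{s-1}$. The gates $x_v^0$ have no inputs. We say that $v$ is alive after step $s$ if $x_v^s$ is alive. We write $u\sim_sv$ if $x_u^s$ and $x_v^s$ are alive and connected in $\Gamma_i$, where $i$ is their layer. Clearly $u\sim_{s-1}v$ implies $u\sim_sv$.

A \emph{relay} $(I,O)$ in step $s$ is a balanced binary tree of new gates. It is fed by the gates $x_u^{s-1}$ for $u$ in the multiset $I$, and its top gate has a wire to $x_v^s$ for each $v\in O$. We always have $|I|,|O|\le K+\Delta$, and each vertex belongs to the set $O$ of at most one relay per step during the whole execution. If $u\in I$ is alive after step $s-1$, then $u\sim_sv$ for all $v\in O$.

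The relay is \emph{safe} if $u\sim_{s-1}v$ for all $u,v\in I\cup O$. A safe relay can be built from the bottom up by safe insertions. We take a vertex out of $I$ or $O$ by deleting its wire.

An \emph{injection step} for $R_j$ has no relays. Instead, each terminal of $R_j$ has a wire to the gate $x_v^s$ of its vertex $v$.

\subsection{Levels}

The steps are grouped into levels $1,\dots,J+1$. Level $j\le J$ defines a set $N_j$ of vertices. For $2\le j\le J+1$ we keep a growing family $\B_j$ of disjoint vertex sets called \emph{clusters}. Each has at most $K$ vertices and induces a connected graph when it is created. The union $U_j$ of these clusters satisfies
\begin{equation}\label{e:cover}
V\setminus N_{j-1}\subseteq U_j .
\end{equation}
Section~\ref{s:clusters} explains how the clusters are chosen.

The components of $G[B]$, for $B\in\B_j$, are the \emph{$j$-blocks}. A new cluster is a block of \emph{rank} $0$. When a block splits, the larger side keeps its rank and the smaller side gets the next rank, so ranks are at most $\log K$. Let $X_j$ be the set of all edges that have ever had exactly one end in some cluster of $\B_j$. Every edge with an end in $U_j$ lies inside a $j$-block or belongs to $X_j$. Let $G_j$ be $G$ with all $j$-blocks contracted.

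\paragraph{Level 1.}
It starts with an injection step for $R_1$. Then come $D_1$ steps, each with a relay $(I,\{v\})$ for every vertex $v$, where $I$ consists of the neighbors of $v$ in $S$. After $r$ of these steps, exactly the vertices with $\dist_S(v,R_1)\le r$ are alive.

The level ends with one further step $s$, which contains the \emph{dense layer}. This layer has a gate for every edge $uv$ of $G$, with inputs $x_u^{s-1}$ and $x_v^{s-1}$ and no outgoing wire. All other layers are called \emph{ordinary}.

In level 1, a relay gate chooses as its parent the alive input that leads to the vertex with the least key. A gate $x_v^s$ chooses $x_v^{s-1}$ whenever that gate is alive. By induction, the root of an alive gate $x_v^s$ in level 1 is $t(v)$. In higher levels, a gate chooses any alive input and keeps it for as long as it can.

\paragraph{Level $j$, for $2\le j\le J$.}
It consists of the following steps.
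\begin{enumerate}[nosep]
\item An injection step for $R_j$.
\item An \emph{entry step}, with a relay $(I,\{v\})$ for each $v\in U_j$. Here $I$ contains $u$ for every present edge $uv\in X_j$ such that $u$ was outside $U_j$ before the update in which $v$ entered $U_j$.
\item $D+2$ \emph{sweeps}, each a block phase followed by an edge step.
\begin{itemize}[nosep]
\item The \emph{block phase} has one step for each rank, in increasing order. A $j$-block $Y$ has the relay $(Y,Y)$ in the step of its rank.
\item The \emph{edge step} has a relay $(I,\{v\})$ for each $v\in U_j$, where $I$ contains $u$ for every present edge $uv\in X_j$.
\end{itemize}
\end{enumerate}
We let $N_j$ be the set of vertices alive after sweep $D+1$. Note that $N_{j-1}\subseteq N_j$.

\paragraph{Level $J+1$.}
It consists of one block phase for the $(J+1)$-blocks.

\medskip
Level 1 has $f\pl$ layers. The higher levels together have $O(\lambda^3)$ steps and $O(\lambda^4)$ layers. In particular $L\le\log n$.

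For every relay, $I\cup O$ lies in one component of $G$. Hence $u\sim_sv$ implies that $u$ and $v$ are connected in $G$. The next lemma is a partial converse.

\begin{lemma}\label{l:span}
\begin{enumerate}[label=(\alph*),nosep]
\item If $2\le j\le J$ and $v\notin N_j$, then no vertex of $N_{j-1}\cup R_j$ is within distance $D$ of $v$ in $G_j$.
\item At the end of level $j\le J$, every vertex outside $U_{j+1}$ is alive, and $u\sim v$ for every edge $uv$ with both ends outside $U_{j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise take a shortest path in $G_j$ from such a vertex to $v$. By~\eqref{e:cover}, all its nodes except possibly the first are blocks, so its edges are in $X_j$. The first node is entirely alive after the first block phase. Each further edge step and block phase makes the next block entirely alive. So $v$ is alive after $D+1$ sweeps, a contradiction.

(b) By~\eqref{e:cover}, the vertices in question lie in $N_j$. For $j=1$, the dense layer gives $u\sim v$. Let $j\ge2$. If both ends are outside $U_j$, use induction. Otherwise $uv$ lies inside a $j$-block or belongs to $X_j$. Both ends are alive before the last sweep, so its block phase or its edge step gives $u\sim v$.
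\end{proof}

\subsection{Choosing the clusters}\label{s:clusters}

Initially, and after each deletion, we process the levels $j=1,\dots,J$ in order. Once $N_j$ is known, and while there is a vertex $v\notin N_j\cup U_{j+1}$, we add to $\B_{j+1}$ a cluster around the first such vertex.

\paragraph{The rule for $j=1$.}
Let $B(r)$ be the ball of radius $r$ around $v$ in $S-U_2$. Take the least $a\ge0$ with
\[
|B((2a+2)g)|\le(1+1/f)\,|B(2ag)|.
\]
The cluster is $B((2a+1)g)$, and its \emph{rim} is $B((2a+2)g)\setminus B(2ag)$.

The ball of radius $D_1$ around $v$ in $S$ avoids $R_1$, so it has at most $K$ vertices. Since $(1+1/f)^f\ge2$, we get $a\le f\lceil\log K\rceil$, that is, $(2a+2)g\le D_1$. The clusters are disjoint, so the rims have total size at most $n/f$.

\paragraph{The rule for $j\ge2$.}
Let $B(r)$ be the set of vertices within distance $r$ of $v$ in $G_j-U_{j+1}$. Let $\mathrm{in}(r)$ count the present edges of $X_j$ inside $B(r)$. Let $\mathrm{out}(r)$ count the edges from $B(r)$ to $V\setminus(B(r)\cup U_{j+1})$. The cluster is $B(r)$ for the least $r$ with $\mathrm{out}(r)\le\mathrm{in}(r)/2$.

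The history of $G_j$ depends only on the deletions, $S$, and $R_1,\dots,R_{j-1}$. So Lemmas~\ref{l:hit} and~\ref{l:span}(a) give $|B(D)|\le K$ whp. Also $B(D)\subseteq U_j$ by Lemma~\ref{l:span}(a) and~\eqref{e:cover}. For $r<D$, the edges counted by $\mathrm{out}(r)$ therefore belong to $X_j$, and $\mathrm{in}(r+1)\ge\mathrm{in}(r)+\mathrm{out}(r)$. If no $r<D$ satisfied the stopping condition, we would have $\mathrm{in}(D)\ge(3/2)^{D-1}\ge K\Delta$, which is impossible.

Thus the cluster has at most $K$ vertices and is a union of $j$-blocks. By induction, $U_{j+1}\subseteq U_j$, $X_{j+1}\subseteq X_j$, and every cluster is a union of $2$-blocks.

\medskip
An edge becomes \emph{promoted} as soon as it has an end in some $B\in\B_2$ while its two ends do not lie in one component of $S[B]$. Every edge of $X_2$ is promoted.

\begin{lemma}\label{l:promoted}
The expected number of promoted edges is $O(m/f+nf^5)$. Moreover, $|X_{j+1}|\le|X_j|/2$ for $2\le j\le J$, and so $|X_{J+1}|=O(n/\log^4n)$.
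\end{lemma}
\begin{proof}
Let $e=uv$ be promoted. Suppose first that $S_e$ has a $u$--$v$ path $P$ with at most $g$ edges. This path is present whenever $e$ is. Let $B(r)$ be the first cluster of $\B_2$ that meets $P$. It is created while $e$ is present, and just before that moment $P$ lies in $S-U_2$. The cluster does not contain $P$, as otherwise $e$ would never be promoted. Hence $u\in B(r+g)\setminus B(r-g)$, which is the rim. There are at most $\Delta n/f=m/f$ such edges.

Suppose next that $\dist_{S_e}(u,v)>g$. Some end of $e$ enters a cluster while $e$ is present. At that time, its ball of radius $g$ in $S$ lies within distance $D_1$ of the center of the cluster, so it has at most $K$ vertices. The same then holds in $S_e$. Thus $e$ is long, and Lemma~\ref{l:long} applies.

For $j\ge2$, a new cluster adds $\mathrm{out}(r)\le\mathrm{in}(r)/2$ edges to $X_{j+1}$, since its edges to earlier clusters are there already. Different clusters count disjoint sets of edges in $\mathrm{in}(r)$. Finally, $|X_2|\le m=O(n\log^7n)$ and $2^{J-1}\ge\log^{11}n$.
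\end{proof}

\subsection{Updating the circuit}

A deletion may create clusters and split blocks, and both require new relays. The main point of the construction is that these relays were already redundant before the deletion.

\begin{lemma}\label{l:safe}
Every deletion can be carried out as a round.
\end{lemma}
\begin{proof}
We build all new relays in the old circuit. Only then do we delete the wires of the deleted edge, and the wires between vertices and the relays of blocks they have left. It remains to show that the new relays are safe in the old circuit.

Let $B$ be a new cluster of $\B_j$. In the old graph it is connected and lies outside the old $U_j$. By Lemma~\ref{l:span}(b), its vertices are alive and equivalent at the end of level $j-1$. So the relays $(B,B)$ are safe. By the same lemma, the entry relay of each $v\in B$ is safe.

Now consider an edge-step relay of $v\in B$ and an input $u$. If $u$ is outside the old $U_j$, then again $u\sim v$ at the end of level $j-1$. Otherwise $u$ entered $U_j$ in an earlier update, so $v$ is an input of the entry relay of $u$. Since $v$ is alive, $u\sim v$ after the entry step. So the edge-step relays are safe too.

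Finally, let a block $Y'$ split off from a block $Y$. In each block phase, the relay of $Y'$ belongs to the step just after that of $Y$. After the step of $Y$, either all vertices of $Y$ are alive and equivalent, or all are dead. In the first case $(Y',Y')$ is safe. In the second case its inputs stay dead forever, and we need not build it.
\end{proof}

\begin{lemma}\label{l:update}
Count all gates, wires, and parent changes that ever occur in ordinary layers. In expectation, there are at most
\[
M_1=(n+m/f^5)f^3\pl\ \text{ in level 1,}\qquad M_2=(m/f+nf^5)\pl\ \text{ in the higher levels.}
\]
All rounds can be computed in expected total time $O(m)+(M_1+M_2)\pl$.
\end{lemma}
\begin{proof}
Level 1 has $O(D_1(n+|S|))$ ordinary gates and wires, where $|S|$ is the initial number of sampled edges. A change in the key of $v$ affects $O(D_1\lambda(1+\deg_Sv))$ gates, and deleting a sampled edge directly affects $O(D_1\lambda)$ gates. Lemma~\ref{l:cell} now gives $M_1$. Each higher step ever has $O(n+|X_2|)$ gates and wires, with at most one parent change per wire. Lemma~\ref{l:promoted} gives $M_2$.

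We compute a round by going through the layers in order and re-evaluating the gates whose inputs have changed, including their keys in level 1. Each gate dies at most once. Growing the clusters of $\B_2$ and inspecting their incident edges takes $O(m)$ time. Growing those of $\B_{j+1}$, for $j\ge2$, takes $O(n+|X_j|)$ time.

To detect promotions inside $B\in\B_2$, we apply Lemma~\ref{l:hlt} to $S[B]$. We number the vertices of $B$ with $O(\lambda)$ bits. Each of them keeps a packed array with one record per unpromoted incident edge, holding the numbers of both ends and the position in the array. A deleted or promoted edge is overwritten by a dummy in constant time. When a component of $S[B]$ splits with smaller side $Y$, we concatenate the arrays of $Y$. By Lemma~\ref{l:pack}, we extract the edges whose other end is not in $Y$. A vertex lies in $Y$ at most $\log K$ times. So the total cost is $(n+m/\log n)\pl$, plus $\pl$ per sampled or promoted edge.

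Let $\widehat G$ consist of the present sampled and promoted edges. Every cluster $B$ is a union of $2$-blocks, so $G[B]$ and $\widehat G[B]$ have the same components. We maintain the blocks by applying Lemma~\ref{l:hlt} to $\widehat G[B]$, inserting newly promoted edges before we perform the deletion. Each operation costs $O(\lambda^2)$, and each edge lies in at most $J$ clusters.
\end{proof}

\section{Decremental Maintenance of the Partitions}

We now maintain $\Pi_1,\dots,\Pi_L$, one layer at a time. To initialize, we regard all old partitions as $\{R\}$. We then treat the construction of the initial circuit as a first round, in which $\Pi_0$ is split into singletons. The statements of Lemma~\ref{l:mono} about classes hold trivially for this round.

\subsection{Supporting data structures}\label{s:forest}

For an ordinary layer $i$, let $F_i$ be the forest of parent pointers on the alive gates of layers below $i$, leaving out the dense layer. Each end of a link of layer $i$ is represented by an extra leaf attached to its gate. We also keep the forest $F_{L+1}$ on all alive gates outside the dense layer.

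\begin{lemma}\label{l:height}
Whp, every tree of every $F_i$ has at most $2^h$ nodes, where $h=O(\lambda^5)$.
\end{lemma}
\begin{proof}
A level-1 gate with root $t$ either belongs to a vertex in the cell of $t$, or lies in a relay fed by such a vertex. By Lemma~\ref{l:cell} there are $2^{O(\lambda^2)}$ of these. Above level 1 there are $O(\lambda^4)$ layers, and each gate has $O(K+\Delta)=2^{O(\lambda)}$ children.
\end{proof}

We store the Euler tour of each tree in a 2--3 tree, as in~\cite{HK}. After the insertions of a round, we make all cuts before all joins, so the size bound holds throughout. A cut, a join, or a root lookup takes $O(h)$ time. With one flag per 2--3 tree node, we can also \emph{mark} items and list the marked items with a given root, in $O(h)$ time per call and per item.

For the dense layer we store the roots $t(v)$ explicitly. Each vertex lists its marked link ends, and each cell lists its vertices that have any.

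\subsection{Maintaining one layer}

Fix a layer $i$, and write $\Pi=\Pi_{i-1}$ and $\Pi'=\Pi_i$. By Lemma~\ref{l:mono}, a round has the following form. Links are inserted with both roots in one class of $\Pi$. Links are deleted, and roots move within their classes. Then classes of $\Pi$ split.

A link \emph{leaves} $A\subseteq R$ if exactly one of its ends has its root in $A$. For now we assume an operation $\textsc{Boundary}(A)$, which \emph{reports} all links leaving $A$ that have not been reported before.

\begin{lemma}\label{l:layer}
Suppose that layer $i$ ever has $M$ links, and that each split of $\Pi$ comes with a list of its smaller side. Then the splits of $\Pi'$ can be produced in the same form in expected total time $O(M+|R|\log^{11}n)$, plus fewer than $|R|$ calls of \textsc{Boundary}. Whp, each call reports at most $\delta$ links. Any object whose root moves only within classes of $\Pi$ has its root in the argument of at most $\log|R|$ calls.
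\end{lemma}

The proof adapts the construction of~\cite{AKL}, which alternates sampling with the removal of small cuts.

\begin{proof}
Let $\ell=\lceil\log|R|\rceil$. On insertion, each link independently gets one of the \emph{colors} $1,\dots,\ell$, each with probability $q$, or else no color.

At the end of each round we define sets of links $E_c$ and partitions $Q_c$ for $c=0,\dots,\ell$. Let $E_0$ be the set of present links and let $Q_0=\Pi$. For $c<\ell$, \emph{stage} $c$ is as follows.
\begin{itemize}[nosep]
\item A class of $Q_c$ is \emph{stalled} if no link of color $c+1$ in $E_c$ leaves it.
\item Every link of $E_c$ that leaves a stalled class is \emph{discarded} at stage $c$.
\item $E_{c+1}$ consists of the links of $E_c$ not discarded at stage $c$ in this or any earlier round.
\item $Q_{c+1}$ arises from $Q_c$ by merging classes along the links of color $c+1$ in $E_c$.
\end{itemize}
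The \emph{regions} are the classes of the common refinement of the partitions $\{A,R\setminus A\}$, over all classes $A$ that have been stalled so far. We need five facts.

\smallskip
(1) \emph{Each $Q_c$ is only refined over time.} Indeed, $E_c$ gains only links inside classes of $\Pi$, and roots move only inside these classes.

(2) \emph{Each $Q_c$ refines the regions, and a present link has been discarded exactly if it joins two regions.} Let $A$ be stalled at stage $c$. No link used to form any of $Q_{c+1},\dots,Q_\ell$ leaves $A$. So at that time no class of any $Q_{c'}$ meets both $A$ and its complement, and by (1) this remains true. Every link leaving $A$ at that time is discarded or has been discarded, and later no further link comes to leave $A$. Conversely, a discarded link keeps leaving the class that caused it to be discarded.

(3) \emph{A link of color $c+1$ can be discarded only at stages below $c$.} If it lies in $E_c$, it leaves no stalled class of $Q_c$ and no class of a later partition. Hence such a link lies in $E_c$ exactly if it is present and has never been discarded.

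(4) \emph{Whp, at most $\delta$ links of $E_c$ leave any stalled class of $Q_c$.} Condition on which links have the colors $1,\dots,c$. This determines $E_c$ and $Q_c$ in all rounds. A link of $E_c$ that leaves a class of $Q_c$ has none of these colors, so it has color $c+1$ independently with probability at least $q$. A class left by more than $\delta$ such links is stalled with probability at most $(1-q)^\delta=n^{-\omega(1)}$. Take a union bound.

(5) \emph{Every region is a class of $Q_\ell$.} By (2), a stalled class is a region. So if a region contains several classes of $Q_c$, none of them is stalled, and it contains at most half as many classes of $Q_{c+1}$.

\smallskip
By (2) and (5), $\Pi'$ arises from $\Pi$ by merging along the colored links and the discarded links alone.

The algorithm runs the stages in order. At stage $c$ it knows $Q_c$ and, by (3), the links of color $c+1$ in $E_c$. A stalled class $A$ lies in one current region $Y$, by (2). If $A\ne Y$, we call \textsc{Boundary} on the smaller of $A$ and $Y\setminus A$, and we split $Y$ accordingly. The links leaving $Y$ have been reported already. So the call reports exactly the links newly discarded because of $A$, and by (4) there are at most $\delta$ of them.

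There are fewer than $|R|$ such splits. An object whose root moves within classes of $\Pi$ stays in its region. That region is at least halved whenever the root lies in the argument of a call. This proves the claims about the calls.

It remains to bound the bookkeeping. We mark the ends of all colored and all reported links. Let $N$ be $|R|$ plus the number of these links, so $\mathbb E N=O(q\ell M+\delta|R|)$.

For each of $Q_1,\dots,Q_\ell$ and $\Pi'$ we apply Lemma~\ref{l:hlt} to a graph whose vertices are the terminals and the classes of $\Pi$. Each terminal is joined to its class, and each link used for that partition joins the classes of its ends. When a class of $\Pi$ splits, we move the terminals and marked ends of the smaller side to the new class. Each graph thus undergoes $O(N\log n)$ updates. Within a round we perform the insertions first. The partition is only refined, so the insertions merge no classes, and the deletions then yield its splits. In total this takes $O(N\log^4n)$ time.

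For each class of $Q_c$ we count the unreported links of color $c+1$ that leave it. At a split, we update the counts by listing the marked ends on the smaller side. Only new classes and classes whose count has changed need to be tested for being stalled. For each $c$ we also keep the terminals in a search tree, ordered by region and then by class of $Q_c$. This lists either $A$ or $Y\setminus A$ in time $O(\log n)$ plus its size. These tasks take $O(N\log^3n)$ time. A link that is neither colored nor reported costs $O(1)$.
\end{proof}

\subsection{Small boundary oracle}

\begin{lemma}\label{l:oracle}
The calls of \textsc{Boundary} made in Lemma~\ref{l:layer} can be answered correctly whp. Including all maintenance, the expected total time is $O(|R|\log^{18}n)$ plus
\begin{enumerate}[label=(\alph*),nosep]
\item $M\pl$ for an ordinary layer $i$, where $M$ counts the gates, wires, and parent changes in the ordinary layers up to $i$;
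\item $O(m)+(m/f+nf^3+mf^3/\log n)\pl$ for the dense layer.
\end{enumerate}
\end{lemma}

\begin{proof}
Each link gets an independent random \emph{label} in $\{1,\dots,W\}$ and a random \emph{fingerprint} of $\Theta(\log n)$ bits. As long as the answers are correct, the calls do not depend on these choices. Call a link \emph{open} if it is present and unreported. For each terminal we maintain the XOR of the fingerprints over all ends of open links rooted there.

Each terminal $t$ will also supply a list of \emph{records}. A record consists of the label of a link end and an address from which that end can be found in $O(\log n)$ time. An end has an odd number of records in the list of $t$ if its link is open and its root is $t$, and an even number otherwise. Dummy records have label $0$ and are ignored.

Consider a call on $A$, and let $Z$ be the set of at most $\delta$ links to be reported. We proceed in three passes.
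\begin{enumerate}[nosep]
\item Find the set $\Lambda$ of labels that occur an odd number of times in the lists of $A$. Only links of $Z$ contribute, so $|\Lambda|\le\delta$.
\item Inspect every record in these lists whose label is in $\Lambda$, and collect the open links found to leave $A$.
\item Compare the XOR of their fingerprints with the XOR of the values stored at the terminals of $A$. If the two differ, find $Z$ by inspecting all ends rooted in $A$.
\end{enumerate}
If pass 2 misses a link, then pass 3 notices this whp.

Let $T$ be the total length of the lists. Pass 2 can miss a link only if two links of $Z$ have the same label. This has probability at most $\delta^2/W\le1/\log^2n$, and the fallback costs $O(T\log n)$. A record of a link outside $Z$ is inspected with probability at most $\delta/W$. In both implementations below, a link has $O(\log^2n)$ records whp. So the inspections and the fallback cost
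\begin{equation}\label{e:inspect}
O(T/\log n+\delta\log^3n)
\end{equation}
in expectation. We now show how to compute $\Lambda$ and extract the matching records.

\paragraph{Ordinary layers.}
The list of $t$ is the Euler tour of its tree in $F_i$. It has one record for each end of an open link and a dummy for every other item. The address is the position in the tour, which has $O(h)$ bits. A word holds $\beta=\log n/\pl$ records.

Every node of the 2--3 tree stores the number of its leaves and the XOR of their fingerprints. A node with at most $\beta$ leaves also stores their records, without addresses, in one word. This information can be recomputed from the children in constant time, so a forest operation still costs $O(h)$.

To obtain a tour of length $T_t$ as a packed list, we descend to the highest nodes that store such a word. This visits $O(h(1+T_t/\beta))$ nodes. We then apply Lemma~\ref{l:pack} to fill in the addresses, find the odd labels, and, once $\Lambda$ is known, extract the matching records. Adding up the parities costs $O(W)$ per terminal. Together with~\eqref{e:inspect}, a call costs
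\[
T\pl/\log n+O(|A|\log^{17}n).
\]
By Lemmas~\ref{l:mono} and~\ref{l:layer}, each node of $F_i$ and each terminal takes part in $O(\log n)$ calls. So the values $T$ sum to $O(M\log n)$, which proves (a).

\paragraph{The dense layer.}
Here we must save a further factor of $\pl$. Each $v\in N_1$ keeps a packed array of $\Delta$ labels, one for each incident open link, padded with dummies. It also keeps the XOR of the corresponding fingerprints.

The list of a cell $Y$ consists of a \emph{snapshot} and a \emph{log}. The snapshot holds the records of all vertices that were in the cell when it was taken, sorted by label. When a vertex enters or leaves the cell, we append its $\Delta$ records to the log. When a link ceases to be open, we overwrite its labels by dummies and append one record for each end, in constant time.

An address is a position in a vertex's array, together with an index into a table of the vertices that have been in the cell since the snapshot. By Lemma~\ref{l:cell}, addresses have $\pl$ bits and a link has $O(\log^2n)$ records whp.

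If the log has more than $\Delta|Y|/f$ records after the roots of a round have been updated, or after a call, we take a new snapshot and empty the log. By Lemma~\ref{l:pack} this costs $|Y|(1+\Delta/\log n)\pl$. That is $f(1/\Delta+1/\log n)\pl$ per record of the log, which also covers the cost of appending vertex arrays. In expectation the logs receive $O(m+n\mu\Delta)=mf^2\pl$ records. Maintenance thus takes $O(m)+(nf^3+mf^3/\log n)\pl$ time.

In a call, we locate all $W$ labels in each snapshot by binary search. This gives their parities and their records, at a cost of $O(W\log n)$ per terminal. Only the logs are scanned, using Lemma~\ref{l:pack}. Let $T'=\Delta\sum|Y|$, summed over the cells of $A$. The lists have total length $O(T')$, and the logs have total length at most $T'/f$. With~\eqref{e:inspect}, the call costs
\[
O(T'/\log n)+T'\pl/(f\log n)+O(|A|\log^{17}n).
\]
Each vertex takes part in $O(\log n)$ calls, so the values $T'$ sum to $O(m\log n)$. This proves (b).
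\end{proof}

\section{Decremental Connectivity}

We now prove Theorem~\ref{t:main}. We maintain the circuit by Lemma~\ref{l:update} and all its partitions by Lemmas~\ref{l:layer} and~\ref{l:oracle}. The links and partitions below a layer do not depend on the colors or labels of that layer, as the proofs of these lemmas require.

\paragraph{Pieces.}
Let $x_v$ be the gate of $v$ in the last step. If $x_v$ is alive, the \emph{piece} of $v$ is the class of its root in $\Pi_L$. Otherwise $v\in U_{J+1}$ by~\eqref{e:cover}, and its piece is its $(J+1)$-block. After the last block phase, each such block is either entirely dead, or entirely alive and within one class.

Vertices in the same piece are connected in $G$. Conversely, an edge outside $X_{J+1}$ has both ends in the same piece. If both ends are outside $U_{J+1}$, this is Lemma~\ref{l:span}(b), and otherwise the edge lies inside a block.

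Pieces are only refined. For classes this follows from Lemma~\ref{l:mono}. A dead block is contained in an old block or in a new cluster, and either of these lay within one old piece.

Let $H$ be the graph whose vertices are the classes of $\Pi_L$ and those dead blocks that have had an incident edge of $X_{J+1}$ since becoming pieces. Its edges are the present edges of $X_{J+1}$. Two vertices are connected in $G$ exactly if their pieces are equal or connected in $H$.

We mark in $F_{L+1}$ the gates $x_v$ of the ends of these edges. An end changes the name of its piece $O(\log n)$ times: when it is on the smaller side of a split, and once when it dies. We find these events by listing marked gates, or by listing the block. So $H$ undergoes $O(|X_{J+1}|\log n+|R|)$ updates.

We apply Lemma~\ref{l:hlt} to $H$. In each round, we attach every new piece by a temporary edge to the piece it came from, then perform the insertions, and then perform the deletions, including those of the temporary edges. Components of $H$ therefore never merge. We keep explicit component names by renaming the smaller side of each split. The potential $\sum|Y|\log|Y|$, summed over the components $Y$, grows by $O(\log n)$ per new vertex and drops by at least the number of vertices renamed. By Lemma~\ref{l:promoted}, all work on $H$ takes $O(n)$ expected time.

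\paragraph{Queries.}
Block names are stored explicitly, so it remains to find the class of an alive gate quickly. We keep a second copy of the Euler tours of $F_{L+1}$ in $(\kappa,2\kappa)$-trees, where $\kappa=\lceil\sqrt f\,\rceil$. Let $\tau=\lceil\lambda/\log\kappa\rceil$. Every node of height $\tau$, and every top node of smaller height, stores the name of the class of its terminal. A query climbs at most $\tau=O(\lambda/\log f)$ nodes from each of its two vertices, and then compares the pieces and their component names in $H$.

A forest operation costs $\kappa\pl$ in this copy. After the forest changes of a round, we recompute the names at the nodes that were modified, using the old $\Pi_L$. The names at all other nodes remain valid by Lemma~\ref{l:mono}. Then, for each split of $\Pi_L$, we rewrite the names in the trees of the smaller side. A tour of length $T$ has $O(1+T/\log n)$ nodes of height at least $\tau$, and each gate is on the smaller side $O(\log n)$ times. So all this rewriting takes $O(M_1+M_2+|R|\log n)$ expected time.

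\paragraph{Total time.}
A deletion visits all layers only if the edge is sampled. For any other edge we start at the dense layer, and we continue upwards only if the edge is promoted or a class has split. The expected costs are as follows.
\begin{itemize}[nosep]
\item The $f\pl$ ordinary layers of level 1 cost $fM_1\pl=(nf^4+m/f)\pl$.
\item Computing the rounds, the $\pl$ higher layers, and the query structure cost
\[
O(m)+\sqrt f\,(M_1+M_2)\pl=O(m)+\bigl(m/\sqrt f+nf^{11/2}\bigr)\pl.
\]
\item The dense layer costs $O(m)+(m/f+nf^3+mf^3/\log n)\pl$.
\item The terms in $|R|$ add up to $O(L\cdot\mathbb E|R|\cdot\log^{18}n)=o(n)$.
\end{itemize}
Choose $C$ so that every factor $\pl$ above is at most $\sqrt f$. Since $f^4\le\log n$, the sum is $O(m+nf^6)$. An error requires one of polynomially many events that each hold whp to fail. This proves Theorem~\ref{t:main}.\qed

\section{Omitted Proofs}\label{s:omitted}

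\begin{proof}[Proof of Lemma~\ref{l:pack}]
Appending takes a constant number of shifts per word. For the other operations, read the list in chunks of at most $(\log n)/4$ bits, each holding $\log n/\pl$ whole records. Consider a left-to-right scan that keeps $\pl$ bits of state and emits at most one record for each record read, and one at the end. Such a scan can process a chunk with a single lookup in a table of size $n^{1/4}2^{\pl}$. We need only $\pl$ different tables, and they can be built in $o(n)$ time.

Numbering the records is a scan of this kind. So is selecting the records that have a given value in a given bit. Two selections per bit implement a stable radix sort. After sorting, one scan lists the values of odd multiplicity.

To filter by $\Lambda$, put one marker record for each element of $\Lambda$ at the front of the list, and sort stably. Each marker then directly precedes the records with its value. One more scan extracts these records, or all the others.
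\end{proof}

\end{document}
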